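\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title{\bf Spurious poles of Pad\'e approximants and the Baker--Gammel--Wills
conjecture for entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}

We disprove the Baker--Gammel--Wills conjecture for entire functions. More precisely, we
construct an entire function whose diagonal Pad\'e approximants $[n/n]$ have poles tending
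to the origin as $n$ runs through all the positive integers. Hence no subsequence converges
uniformly on any neighbourhood of the point of interpolation.

The construction starts from nilpotent tridiagonal matrices with off-diagonal entries of
modulus one. The maximum principle on the variety of these matrices shows that a fixed
proportion of their truncations can have arbitrarily large eigenvalues.

From them we obtain finite continued fractions which converge very fast but are unstable at
every step. These are then joined in such a way that each spurious pole is removed only
after a new one has appeared.

\end{abstract}

\medskip

\noindent{\it (2020) AMS Mathematics Subject Classification}: 41A21, 30E10, 47B36.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

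In \cite{CMV}, Cantero, Moral and Vel\'azquez treated the rational approximants of a
Carath\'eodory function as resolvents of finite truncations of a unitary band matrix. The
only obstruction to uniform convergence then comes from the spurious eigenvalues of the
truncations. They showed that these can be avoided locally by passing to a subsequence: with
at most one exception, every point off the support of the measure has a neighbourhood on
which a subsequence converges uniformly. Their proof depends on the normality of the
truncations. Without normality we are in the general setting of Pad\'e approximation, where
the corresponding question is a classical one. We begin by recalling it.

Let $\Phi$ be holomorphic at $z=0$. Its diagonal Pad\'e approximant $[n/n]$ is the rational
function $p/q$, where $p$ and $q\not\equiv0$ are polynomials of degree at most $n$ with
$q\Phi-p=O(z^{2n+1})$. In 1961 Baker, Gammel and Wills \cite{BGW} made a conjecture, also
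known as the Pad\'e conjecture. In its usual form it says that, if $\Phi$ is meromorphic in
a disk centred at the origin, then a subsequence of $([n/n])_{n\geq1}$ converges to $\Phi$
uniformly on the compact subsets of the disk which omit the poles.

For a finite disk this was disproved by Lubinsky \cite{Lu03}, and Buslaev \cite{Bu02} found
a holomorphic counterexample. Both functions have non-polar singularities at a finite
distance. Both are given by continued fractions with bounded coefficients, so their
approximants do converge uniformly near the origin. These examples therefore leave open the
conjecture for entire functions and for functions meromorphic in the plane. They also leave
open its local form, which only asks for a subsequence converging uniformly on some
neighbourhood of the origin. See \cite{St97,Lu14} for surveys of the variants of the
conjecture.

For entire functions the known evidence is favourable. The whole sequence converges in
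measure and in capacity \cite{Nu70,Po73}, although a subsequence can be unbounded at each
point $z\neq0$ \cite{Wa74}. The conjecture holds for the generating functions of totally
positive sequences \cite{ArEd70}, for functions with very rapidly decreasing coefficients
\cite{Lu85}, and for a residual set of entire functions \cite{Bo83,Lu85,Lu19}. We prove
that it is nevertheless false, even in the local form. There is an entire function such that
\begin{equation}\label{MAIN}
\lim_{n\to\infty}\,\min\{|z| : z \mbox{ is a pole of } [n/n]\}=0,
\end{equation}
and such functions are dense among the entire functions (Theorem \ref{THM}). The difficulty
is that no index $n$ can be left out.

We work in the variable $x=1/z$. If $f$ is meromorphic at infinity, $\ord f$ is its order of
vanishing there, which is negative for a pole. The denominator of a rational function $\pi$
is the monic polynomial in its reduced form, and $d(\pi)$ is the degree of this polynomial.
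By poles we always mean finite poles. We call $\pi$ a {\it $k$-approximant} of $f$ if
$$
\ord(f-\pi)>2d(\pi)-k,
$$
and a {\it convergent} of $f$ if this holds with $k=0$. The following facts are classical
\cite{NiSo91}. The convergents are the truncations of the continued fraction of $f$ with
polynomial partial denominators. There is at most one for each value of $d(\pi)$, and those
with $d(\pi)\leq n$ depend only on the expansion of $f$ up to $x^{-2n}$. If
$f(x)=\Phi(1/x)$, then $[n/n](1/x)$ is the last convergent with $d(\pi)\leq n$. So we need a
function holomorphic in $\overline\C\setminus\{0\}$ whose convergents have larger and larger
poles.

Section 2 deals with finite continued fractions whose only pole is $x=0$. They correspond to
nilpotent tridiagonal matrices. We show that, with all the partial numerators of modulus
one, a fixed proportion of the truncations can have large eigenvalues. The reason is that
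each doubling of the length forces a displacement of the diagonal entries, and displacements
at different scales are orthogonal.

In Section 3 a second use of the maximum principle passes from a fixed proportion of the
indices to all of them. The price is that the presence of a large pole is replaced by a
weaker property, which we call resonance. We then prove that resonance, together with a few
interpolation conditions, forces large poles again, in a way that survives rational
modifications of small degree.

Section 4 uses these continued fractions to prolong a given one, moving its singularities
closer to $x=0$ while every new convergent keeps a large pole. The iteration of this step in
Section 5 gives (\ref{MAIN}).

Several ingredients come from elsewhere. Lemma \ref{PROPER} is a form of the finiteness of
the additive inverse eigenvalue problem \cite{Fr77}. The variety of nilpotent tridiagonal
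matrices, and its points given by roots of unity, are familiar from the quantum cohomology
of flag manifolds \cite{GiKi95}. Freezing the active constraints, as in Theorem \ref{RES},
is the idea of \cite{BeFi81}. The rational modifications are Christoffel and Geronimus
transformations, and Lemma \ref{FOLD} is the identity behind the folding lemma for continued
fractions \cite{Me73}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Truncations of nilpotent continued fractions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The letter $C$ stands for positive absolute constants, not always the same, and
$|f|_\rho:=\sup_{|x|=\rho}|f(x)|$. For a rational function $f$,
$$
\|f\|:=\exp\Big(\frac1{2\pi}\int_0^{2\pi}\log|f(e^{i\theta})|\,d\theta\Big)
$$
is its Mahler measure. It is multiplicative, and $\|x-a\|=\max\{1,|a|\}$. A polynomial of
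degree at most $n$ satisfies $\|p\|\leq\|p\|_{L^2}\leq|p|_1\leq2^n\|p\|$, where $L^2$ refers
to the unit circle. If $f$ is a quotient of two such polynomials and $\rho\geq1$, then
\begin{equation}\label{MAHLER}
\|f\|\leq\rho^n|f|_\rho, \qquad |f(x)|\leq(\rho+1)^{2n}\|f\|,
\end{equation}
the second inequality holding when $|x|\leq\rho$ and $x$ is at distance at least 1 from the
poles.

Two classical results will be used repeatedly.

\medskip

\noindent{\bf Theorem A.} (Cartan, see \cite{Le96}) {\it If $p$ is a monic polynomial of
degree $n$ and $\eta>0$, then $|p|\geq\eta^n$ outside finitely many disks of total radius at
most $2e\eta$.}

\medskip

\noindent{\bf Theorem B.} (see \cite{Ch89}) {\it Each solution of a system of fewer than $n$
holomorphic equations in $n$ complex unknowns is the centre of a non-constant holomorphic
disk of solutions.}

\medskip

Let $p$ be any polynomial of degree at most $n$ and $0<\eta<1$. Theorem A, applied to the
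factor of $p$ with zeros in $|x|\leq2\rho$, shows that
\begin{equation}\label{MINMOD}
|p(x)|\geq(\eta/C)^n|p|_\rho
\end{equation}
for $|x|\leq\rho$ outside disks of total radius at most $\eta\rho$.

A {\it chain} of length $K$ consists of monic polynomials $B_1,\dots,B_K$ of degrees
$m_j\geq1$ and complex numbers $q_1,\dots,q_{K-1}$, its couplings. We write
$n_j:=m_1+\dots+m_j$, and we call $M:=n_K$ the degree of the chain. The truncations have
determinants
$$
D_{i,j}:=\det\begin{pmatrix}
B_{i+1}&q_{i+1}&&\\ 1&B_{i+2}&\ddots&\\ &\ddots&\ddots&q_{j-1}\\ &&1&B_j
\end{pmatrix},
\qquad D_{i,i}:=1,\quad D_{i,i-1}:=0.
$$
These are monic polynomials of degree $n_j-n_i$. For $i\leq j\leq l$ they satisfy the usual
identities
\begin{gather}
D_{i,l}=D_{i,j}D_{j,l}-q_jD_{i,j-1}D_{j+1,l}, \label{SPLIT}\\
\frac{D_{i+1,l}}{D_{i,l}}-\frac{D_{i+1,j}}{D_{i,j}}
=q_{i+1}\cdots q_j\,\frac{D_{j+1,l}}{D_{i,j}D_{i,l}}. \label{DIFF}
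\end{gather}
The function of the chain is
$$
f:=\frac{D_{1,K}}{D_{0,K}}=\cfrac{1}{B_1-\cfrac{q_1}{B_2-\cdots}}\,.
$$
If no coupling vanishes, its convergents are $\pi_j:=D_{1,j}/D_{0,j}$, $0\leq j\leq K$, with
$d(\pi_j)=n_j$ and $\ord(f-\pi_j)=n_j+n_{j+1}$, where $n_{K+1}:=\infty$. The chain is
{\it nilpotent} if $D_{0,K}=x^M$. The dilation $B_j(x)\mapsto a^{m_j}B_j(x/a)$,
$q_j\mapsto a^{m_j+m_{j+1}}q_j$ multiplies the zeros of every $D_{i,j}$ by $a$.

\begin{lem}\label{PROPER}
Fix $m_1,\dots,m_K$. If the couplings and the coefficients of $D_{0,K}$ are bounded, so are
the coefficients of the $B_j$. Only finitely many chains have given couplings and given
$D_{0,K}$.
\end{lem}

\begin{proof}
If the first statement fails along a sequence, dilate each chain so that the largest zero of
$B_1\cdots B_K$ has modulus 1. A limit chain has null couplings and $B_1\cdots B_K=x^M$,
which is absurd. The second statement follows because a compact affine algebraic set is
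finite.
\end{proof}

In the rest of this section all the $m_j$ are equal to some $m$, on which no constant will
depend. Let $b_j$ be the arithmetic mean of the zeros of $B_j$ and $S_j:=b_1+\dots+b_j$. The
sum of the zeros of $D_{i,j}$ is $m(S_j-S_i)$.

When $K=2^s$, we let $I=(i,l]$ run over the dyadic subintervals of $(0,K]$ of length
$|I|\geq2$, so that $\sum_I|I|=sK$. The Haar coefficients of $(b_j)$ are
$$
\sigma_I:=\frac{2S_{(i+l)/2}-S_i-S_l}{|I|}.
$$
The next proposition is the source of all our spurious poles.

\begin{prop}\label{HAAR}
For any $m\geq1$ and $s\geq0$ there is a nilpotent chain of length $K=2^s$ with $|q_j|=1$
for all $j$ and
$$
\prod_I|\sigma_I|^{|I|}\geq2^{-sK}.
$$
\end{prop}

\begin{proof}
The case $s=0$ is trivial. Given such a chain of length $K$, put $n:=Km$ and consider the
chains of length $2K$ with couplings $q_1,\dots,q_{K-1},t^{2n},q_1,\dots,q_{K-1}$. The
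unknowns are $t$ and the $2n$ coefficients of $\mathbf B=(B_1,\dots,B_{2K})$. Let
$\mathbf B^0$ consist of two copies of the given polynomials. By (\ref{SPLIT}), nilpotency
means that
\begin{equation}\label{CURVE}
D_{0,K}D_{K,2K}=x^{2n}+t^{2n}E, \qquad E:=D_{0,K-1}D_{K+1,2K}.
\end{equation}
The solutions with $|t|\leq1$ form a compact set $\cK$. On $\cK$ the coefficient
$\sigma:=\sigma_{(0,2K]}$ is the mean of the zeros of $D_{0,K}$, and these zeros are
$O(|t|)$ by (\ref{CURVE}). Thus
$$
\Psi:=|t|^{-2K}\prod_I|\sigma_I|^{|I|}
$$
is bounded on $\cK\cap\{t\neq0\}$.

We first show that $\sup\Psi\geq2^{-2(s+1)K}$. By the three-term recurrence, the resultants
of consecutive polynomials $D_{0,j-1},D_{0,j}$, $j\leq K$, all have modulus 1. At
$\mathbf B^0$ we have $D_{0,K}=x^n$, so $|D_{0,K-1}(0)|=1$. The same applies to the other
factor of $E$, whence $|E(0)|=1$. List the roots $\xi_1^0,\dots,\xi_{2n}^0$ of
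$\xi^{2n}=-E(0)$ in cyclic order, and consider the system
\begin{gather*}
D_{0,K}=\prod_{i\leq n}(x-t\xi_i), \qquad D_{K,2K}=\prod_{i>n}(x-t\xi_i),\\
\xi_i^{2n}+E(t\xi_i)=0, \quad 1\leq i\leq2n.
\end{gather*}
These are $4n$ equations in $4n+1$ unknowns, satisfied at $(\mathbf B^0,0,\xi^0)$. On the
disk given by Theorem B, $t$ does not vanish identically, for otherwise $\mathbf B$ and
$\xi$ would be constant by Lemma \ref{PROPER}. Near the centre, where $t\neq0$, the points
$t\xi_i$ are $2n$ distinct zeros of the monic polynomial $x^{2n}+t^{2n}E$. Hence
(\ref{CURVE}) holds there. As we approach the centre,
$$
\Big|\frac\sigma t\Big|\to\frac{|\xi_1^0+\dots+\xi_n^0|}{n}
=\frac1{n\sin(\pi/2n)}>\frac12,
$$
while the other $\sigma_I$ tend to those of the two copies. This gives the lower bound.

Now let $\epsilon>0$. The function $|t|^\epsilon\Psi$, extended by 0 at $t=0$, is continuous
on $\cK$. Among its points of maximum take one with the largest $|t|$. If $|t|<1$, this
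point is the centre of a disk in $\cK$, on which $t$ is not constant by Lemma \ref{PROPER}.
Near the centre $\log(|t|^\epsilon\Psi)$ is harmonic, hence constant, which contradicts the
choice of $|t|$. So $|t|=1$. Letting $\epsilon\to0$ we get $\max_{|t|=1}\Psi=\sup\Psi$, and
this completes the induction.
\end{proof}

We have to make sure that these Haar coefficients are not caused by a few huge entries. The
exponents in the next lemma are not optimal. What matters is that $0.97<1$.

\begin{lem}\label{UPPER}
Let $R\geq1$ and let $s$ be large enough in terms of $R$. If a chain of length $K\leq2^s$
has $|q_j|\leq1$ and all the zeros of $D_{0,K}$ in $|x|\leq R$, then
$$
|b_j|\leq s^{1.01}, \qquad |S_j|\leq Ks^{0.97}, \qquad 1\leq j\leq K.
$$
\end{lem}

\begin{proof}
Let $\beta\geq10$ be a bound for the zeros of all the $B_j$, and $L:=\log3\beta$. By the
three-term recurrence, the zeros of $D_{i,j}$ lie in $|x|\leq\beta+2$, and
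$|D_{i,j}|_\beta\leq(3\beta)^{m(j-i)}$. For $0\leq T\leq K$ put
$$
u^-_{j,T}:=\frac{D_{i,j-1}}{D_{i,j}},\quad u^+_{j,T}:=\frac{D_{j+1,l}}{D_{j,l}},
\qquad i:=\max\{j-T,0\},\quad l:=\min\{j+T,K\},
$$
and $u_j^\pm:=u^\pm_{j,K}$. We claim that, for $\eta\geq4$,
\begin{equation}\label{TAIL}
|u_j^\pm-u_{j,T}^\pm|\leq\tfrac13\eta^{-mT}
\end{equation}
on $|x|\leq\beta$, outside disks of total radius at most $C\eta L\log(2+\frac K{T+1})$.

Indeed, let $T_0:=T$ and $T_{\nu+1}:=T_\nu+1+\lfloor T_\nu/L\rfloor$. The end of the chain
is reached in at most $CL\log(2+\frac K{T+1})$ steps. Apply Theorem A to the denominator of
each $u^\pm_{j,T_\nu}$. By (\ref{DIFF}), the difference of two consecutive terms has a
numerator of degree at most $mT_\nu/L$, which is bounded by $e^{mT_\nu}$. The difference is
thus at most $\eta^{-1}(e/\eta^2)^{mT_\nu}$, and summation gives (\ref{TAIL}).

First let $\beta$ be the largest modulus of a zero of the $B_j$, attained for the index $j$,
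and assume $\beta\geq10$. Take $T=0$ and $\eta=4$. If $\beta>R+CL\log(2+K)$ with $C$ large,
there is a circle $|x|=\rho\in(R,\beta)$ on which $|u^-_{j-1}|,|u_j^+|\leq1/3$ and
$|B_j|\geq1$. Since
$$
D_{0,K}=D_{0,j-1}D_{j,K}(B_j-q_{j-1}u_{j-1}^--q_ju_j^+),
$$
Rouch\'e's theorem puts all the zeros of $D_{0,j-1}B_jD_{j,K}$ inside this circle, a
contradiction. Hence $\beta\leq R+C\log(3\beta)\log(2+K)$. For large $s$ this implies
$\beta\leq s^{1.01}$, and also $\beta\leq s^{0.97}$ when $K\leq s^{1.01}$.

It remains to bound $S_j$ for $K>s^{1.01}$ and $j<K$. Now take $\beta:=s^{1.01}$,
$T:=\lceil K/\beta\rceil$ and $\eta:=\beta^{0.9}$. There is a circle
$|x|=\rho\in(R,\beta^{0.95})$ on which (\ref{TAIL}) holds, and on which
$D_{i,j},D_{j,l},D_{i,l}$ satisfy the bound of Theorem A. On it
$|u^\pm_{j,T}|\leq(3\beta/\eta)^{mT}$, so the functions
$$
\frac{D_{0,K}}{D_{0,j}D_{j,K}}=1-q_ju_j^-u_j^+, \qquad
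\frac{D_{i,l}}{D_{i,j}D_{j,l}}=1-q_ju_{j,T}^-u_{j,T}^+
$$
differ by at most $(3\beta/\eta^2)^{mT}$. The second one has modulus at least
$(\eta/3\beta)^{2mT}$, which is larger because $\eta^4>27\beta^3$. They therefore have the
same winding number, which is at most $2mT$. For the first function this number counts the
zeros of $D_{0,j}D_{j,K}$ outside the circle. Hence
$|S_j|\leq K\rho+2T(\beta+2)\leq Ks^{0.97}$.
\end{proof}

\begin{thm}\label{DENSITY}
Let $\theta:=10^{-4}$. For any $R\geq1$ there is a $K$ with the following property. For
every $m\geq1$, some nilpotent chain of length $K$ with $m_j=m$ and $|q_j|=1$ has at least
$\theta K$ indices $j$ for which $D_{0,j}D_{j,K}$ has a zero in $|x|>R$.
\end{thm}

\begin{proof}
Take the chain of Proposition \ref{HAAR} with $s$ large, and suppose that it has fewer than
$\theta K$ such indices. Call $j$ an anchor if $j\in\{0,K\}$, or if $2\leq j\leq K-2$ and
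none of $j-1,j,j+1$ is such an index.

We claim that, if $i<j$ are anchors, the zeros of $D_{i,j}$ lie in $|x|\leq C_0R$ for an
absolute constant $C_0\geq1$. This is clear if $i=0$ or $j=K$. Otherwise, by (\ref{DIFF}),
$$
E:=\frac{f-\pi_j}{f-\pi_{i-1}}=q_i\cdots q_j\frac{D_{0,i-1}D_{j+1,K}}{D_{0,j}D_{i,K}}
=1-\frac{x^MD_{i,j}}{D_{0,j}D_{i,K}}.
$$
In $R<|x|<\infty$ this function has no zeros or poles, and it equals 1 exactly at the zeros
of $D_{i,j}$. Their number is less than $\nu:=\ord E=2m(j-i+1)$. Hence a suitable branch of
$E(R/z)^{1/\nu}$ is holomorphic in the unit disk, vanishes only at 0 and omits the value 1.
Functions of this kind are uniformly bounded on $|z|=1/2$. Indeed, they form a normal family
in the punctured disk by Montel's theorem, and by Rouch\'e's theorem they cannot tend to
infinity on that circle. By Schwarz's lemma $|E|<1$ for $|x|>C_0R$, which proves the claim.

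Let $\tilde S$ be the piecewise linear function which agrees with $S$ at the anchors, and
let $\tilde\sigma_I$ be the corresponding Haar coefficients. By the claim, the slopes of
$\tilde S$ are bounded by $C_0R$. Bessel's inequality gives
\begin{equation}\label{BESSEL}
\sum_I|I|\,|\tilde\sigma_I|^2\leq K(C_0R)^2.
\end{equation}
A gap is an open interval $J$ of length $|J|\geq2$ between consecutive anchors. The gaps
have total length at most $2(3\theta K+2)\leq7\theta K$. Lemma \ref{UPPER}, applied to the
part of the chain between the two anchors, shows that $|S_j-\tilde S_j|\leq2|J|s^{0.97}$ for
$j\in J$.

Say that $I$ is exceptional if its midpoint or one of its endpoints lies in a gap $J$ with
$|I|\leq|J|s^{0.98}$. For the other intervals $|\sigma_I-\tilde\sigma_I|\leq8s^{-0.01}$. The
dyadic intervals of a given length $\ell$ which meet $J$ have total length at most
$|J|+2\ell$. So the exceptional intervals have total length at most
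$$
\sum_J(s|J|+4|J|s^{0.98})\leq35\theta sK.
$$
By (\ref{BESSEL}), the intervals with $|\tilde\sigma_I|>s^{-0.01}$ have total length at most
$\theta sK$. Finally, $|\sigma_I|\leq s^{1.01}$ for every $I$, by Lemma \ref{UPPER}.
Therefore
$$
-\log2\leq\frac1{sK}\sum_I|I|\log|\sigma_I|
\leq36\theta\log s^{1.01}+(1-36\theta)\log(9s^{-0.01}),
$$
which is false for large $s$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Resonant chains and approximants without large poles}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a nilpotent chain and $1\leq j<K$ we define
$$
F_j:=\frac{q_jD_{0,j-1}D_{j+1,K}}{x^M}=\frac{D_{0,j}D_{j,K}}{x^M}-1.
$$
If no coupling vanishes, $F_j=(f-\pi_j)/(\pi_j-\pi_{j-1})$. So $F_j$ compares the error of a
convergent with the last correction made. Let $\rho_0>1$ be a large absolute constant, to be
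fixed in Proposition \ref{RIGID}.

\begin{defn}
A nilpotent chain of length $K\geq2$ is {\it resonant} if $|F_j|_{\rho_0}\geq1$ for all
$1\leq j<K$.
\end{defn}

No coupling of a resonant chain vanishes, and the reversed chain is resonant too. Resonance
is easy to obtain with large couplings. The point of the next theorem is that their
geometric mean can be arbitrarily small.

\begin{thm}\label{RES}
Given $\gamma\in(0,1/2)$ and $\Lambda>0$, there is a $K$ such that, for every large enough
$M$, some resonant chain of length $K$ and degree $M$ satisfies
$$
m_1\geq(1-\gamma)M, \qquad \min_jm_j\geq\frac{\gamma M}{2K}, \qquad
|q_1\cdots q_{K-1}|\leq e^{-\Lambda M}.
$$
\end{thm}

\begin{proof}
Choose $R$ with $\rho_0^2R^{-\theta\gamma}\leq e^{-\Lambda}$. Denote by $K-1$ the length
given by Theorem \ref{DENSITY}, and take the corresponding chain with
$m:=\lfloor\gamma M/(K-1)\rfloor$. Dilate it by $\rho_0/R$, and put in front of it the
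polynomial $x^{M-(K-1)m}$ with a null coupling. The result is nilpotent of degree $M$. For
$j$ in a set $\cG$ of at least $\theta(K-1)$ indices, we have $|q_j|=(\rho_0/R)^{2m}$ and
$F_j$ takes the value $-1$ in $|x|>\rho_0$, so that $|F_j|_{\rho_0}\geq1$.

Hence the set $\cK$ of nilpotent chains with these degrees such that
$$
|q_j|\leq\rho_0^{m_j+m_{j+1}} \mbox{ for all } j, \qquad
|F_j|_{\rho_0}\geq1 \mbox{ for } j\in\cG,
$$
is not empty. It is compact by Lemma \ref{PROPER}, and $h:=\prod_{j\in\cG}q_j$ does not
vanish on it. Among the points of $\cK$ which minimize $|h|$, take one whose vector of
coefficients and couplings has maximal Euclidean norm. At this point
$$
|q_1\cdots q_{K-1}|\leq\rho_0^{2M}R^{-2m\theta(K-1)}\leq e^{-\Lambda M}.
$$

Call $j$ saturated if $|q_j|=\rho_0^{m_j+m_{j+1}}$. Since $F_j$ has leading term
$q_jx^{-m_j-m_{j+1}}$ at infinity, a saturated index satisfies $|F_j|_{\rho_0}\geq1$.
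Suppose that $|F_i|_{\rho_0}<1$ for some $i$. Then $i$ is neither saturated nor in $\cG$.
For each saturated $j$ we keep $q_j$ fixed. For each other $j\in\cG$ we keep fixed the value
of $F_j$ at one point of $|x|=\rho_0$ where $|F_j|\geq1$. Together with nilpotency, these
are at most $M+K-2$ equations in $M+K-1$ unknowns. The disk given by Theorem B lies in $\cK$
near its centre. By the minimum modulus principle $h$ is constant on it. But the Euclidean
norm has no local maximum on a non-constant holomorphic disk. This contradiction shows that
the chain is resonant.
\end{proof}

Reversal of a chain has a simple algebraic description. If $f=p/Q$ vanishes at infinity and
has denominator $Q$, we define its {\it dual} by
$$
f^\vee:=p^\vee/Q, \qquad pp^\vee\equiv1\pmod Q, \qquad \deg p^\vee<\deg Q.
$$
Then $f^{\vee\vee}=f$ and, for polynomials $X,Y$,
\begin{equation}\label{DUAL}
Xf-Y/Q \mbox{ is a polynomial} \iff Yf^\vee-X/Q \mbox{ is a polynomial}.
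\end{equation}
By (\ref{DIFF}), the dual of the function of a chain is the function $D_{0,K-1}/D_{0,K}$ of
the reversed chain, divided by $q_1\cdots q_{K-1}$.

Non-null multiples of the functions of resonant chains will be called {\it resonant
functions}. Their duals are resonant. Monic polynomials have Mahler measure at least 1, so
Theorem \ref{RES} gives resonant functions with
\begin{equation}\label{FAST}
f=\frac p{x^M}, \qquad \deg p\leq\gamma M, \qquad \|f\|=1, \qquad
\|f^\vee\|\geq e^{\Lambda M}.
\end{equation}

A resonant function may still have convergents without large poles. We show next that, at
each intermediate index, all the $k$-approximants of this kind make almost the same non-null
error at a certain point. In particular, none of them interpolates $f$ there.

\begin{prop}\label{RIGID}
There are absolute constants $\rho_0$ and $\kappa>0$ with the following property. Let $f$ be
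a resonant function, $m:=\min_jm_j$, $1\leq k\leq\kappa m$ and $\log M\leq\kappa m$. There
exist points $x_j$ with $|x_j|=2000$ and numbers $v_j\neq0$, $1\leq j<K$, such that any
$k$-approximant $\pi$ of $f$ without poles in $|x|>100$ is in one of the following cases.
\begin{enumerate}
\item $d(\pi)<k$ and $\|f-\pi\|\geq4^{-M}\|f\|$.
\item $d(\pi)\geq M$ and $\|f-\pi\|\leq4^M/\|f^\vee\|$.
\item $|(f-\pi)(x_j)-v_j|\leq2^{-m}|v_j|$ for some $j$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $f$ is the function of the chain and that $\kappa\leq1/10$. Let $X$ be
the denominator of $\pi$, and $n_j\leq d:=d(\pi)<n_{j+1}$. If $\pi\neq\pi_j$, then
$\ord(\pi-\pi_j)\leq d+n_j<\ord(f-\pi_j)$, and so
\begin{equation}\label{NEAR}
2d-k<\ord(\pi-\pi_j)\leq d+n_j.
\end{equation}
In any case $d<n_j+k$.

If $j=0$, then $Xf$ vanishes at infinity, so it is orthogonal in $L^2$ to the polynomial
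$X\pi$. Thus $\|Xf\|\leq\|X(f-\pi)\|_{L^2}\leq4^M\|X(f-\pi)\|$, which is case 1.

If $j=K$, the polynomial $Y:=x^MX(f-\pi)$ has degree less than $k$. So $Yf^\vee$ vanishes at
infinity, and by (\ref{DUAL}) it differs from $X/x^M$ by a polynomial. Thus
$\|Yf^\vee\|\leq\|X\|_{L^2}\leq4^M\|X\|$, which is case 2.

Now fix $1\leq j<K$, and let $\cE$ be the set of approximants under consideration with this
index. If $\cE$ is empty, $x_j$ and $v_j$ are arbitrary. Otherwise we divide $x$ by 100, so
that the poles lie in $|x|\leq1$ and $|F_j|_{\rho_1}\geq1$, where $\rho_1:=\rho_0/100$. Put
$Q:=D_{0,j-1}$, $D:=D_{0,j}$ and $h:=q_1\cdots q_{j-1}$, so that $\pi_j-\pi_{j-1}=h/(QD)$.
For $\pi\in\cE$ the polynomials
$$
\alpha:=XQ(\pi-\pi_{j-1})/h, \qquad \beta:=XD(\pi-\pi_j)/h
$$
satisfy $X=\alpha D-\beta Q$. By (\ref{NEAR}), $\deg\beta<k$. Hence $\alpha$ is monic of
degree $d-n_j<k$.

Fix one $\hat\pi\in\cE$, with associated polynomials $\hat X,\hat\alpha,\hat\beta$, and
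define
$$
\xi:=Q/\hat X,\qquad G:=\hat X^2(f-\hat\pi)/h,\qquad E:=X/\hat X,\qquad
\omega:=\beta\hat\alpha-\hat\beta\alpha.
$$
These functions have no poles in $|x|>1$, and $\ord\xi\geq m$. Direct substitution gives
\begin{gather}
\frac{f-\pi}{f-\hat\pi}=1-\frac\omega{EG}, \qquad \hat\alpha E=\alpha-\omega\xi,
\label{ID1}\\
\hat\alpha^2F_j=\hat\alpha\xi G+\hat\alpha\hat\beta\,\xi(\xi G+\hat\alpha), \qquad
G=-\hat\alpha\hat\beta+\frac{\hat\beta^2Q}D+\frac{\hat X^2(f-\pi_j)}h. \label{ID2}
\end{gather}
We will show that $G$ is large, while $E$ and $\omega$ are not.

Let $T:=|\xi|_{20}|G|_{20}/|\hat\alpha|_{20}$. By (\ref{ID2}), $-\hat\alpha\hat\beta$ is the
polynomial part of $G$. Hence $|\hat\alpha\hat\beta|_{20}\leq2k|G|_{20}$ and
$$
|\hat\alpha^2F_j|_{20}\leq3k(T+T^2)|\hat\alpha|_{20}^2.
$$
By (\ref{MINMOD}), $|\hat\alpha|\geq C^{-k}|\hat\alpha|_{20}$ on some circle of radius
$\rho\in[\rho_1/2,\rho_1]$. Since $|F_j|_\rho\geq1$ and $\ord(\hat\alpha^2F_j)\geq m$,
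Schwarz's lemma gives $1\leq C^k(T+T^2)(40/\rho_1)^m$. So, if $\rho_1$ is large,
\begin{equation}\label{TLARGE}
T\geq(\rho_1/C)^{m/2}.
\end{equation}

Next we bound $E$, which has no zeros in $|x|>1$. The function
$$
\Delta:=\alpha\hat\alpha\Big(\frac{E'}E-\frac{\alpha'}\alpha
+\frac{\hat\alpha'}{\hat\alpha}\Big)
$$
has order at least $m-4k\geq m/2$ by (\ref{ID1}), and it differs from
$\alpha\hat\alpha E'/E$ by a polynomial. As $|E'/E|_2\leq2M$, Cauchy's estimates give
$|\Delta|\leq4M2^{-m/2}|\alpha\hat\alpha|_2$ for $|x|\geq4$. On some circle of radius
between 4 and 5 we have $|\alpha\hat\alpha|\geq C^{-k}|\alpha\hat\alpha|_2$. There
$|\Delta/(\alpha\hat\alpha)|\leq1/5$, if $\kappa$ is small. Integrating over this circle we
find
$$
|p_n|\leq(2k+1)5^n, \qquad p_n:=\frac1{2\pi i}\oint x^n\frac{E'}E\,dx.
$$
Since $E=x^{p_0}\exp(-\sum_{n\geq1}p_nx^{-n}/n)$, it follows that $C^{-k}\leq|E|\leq C^k$
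for $10\leq|x|\leq20$.

By (\ref{ID1}), $-\omega\xi$ is the sum of the negative powers in the expansion of
$\hat\alpha E$. Thus $|\omega\xi|\leq C^k|\hat\alpha|_{20}$ for $|x|\geq15$. Apply
(\ref{MINMOD}) to $\omega$ on a circle of radius between 15 and 20, and then the maximum
principle to $\xi$. This gives $|\omega|_{20}|\xi|_{20}\leq C^k|\hat\alpha|_{20}$.

Finally, let $x_j$ be a point of $|x|=20$ where $|G|$ is maximal, and
$v_j:=(f-\hat\pi)(x_j)\neq0$. They do not depend on $\pi$. At $x_j$ we have
$|\omega/(EG)|\leq C^k/T$, which is at most $2^{-m}$ by (\ref{TLARGE}) when $\rho_0$ is
large. In view of (\ref{ID1}), this is case 3.
\end{proof}

As a first consequence we obtain a function with a very weak large pole, whose convergents
either have a large pole or are poor approximations.

\begin{cor}\label{SEED}
Let $\Lambda'>0$, let $N$ be large enough in terms of $\Lambda'$, and let $|\lambda|\leq1$,
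$|y|=60$. There is a rational function $\Gamma$, vanishing at infinity, with denominator
$(x-\lambda)^N(x-y)$ and residue $e^{-\Lambda'N}$ at $y$, such that:
\begin{enumerate}
\item $|\Gamma(x)|\leq(C/|x-\lambda|)^N$ for $|x-\lambda|\leq1$.
\item Any convergent $\pi$ of $\Gamma$ without poles in $|x|>8$ satisfies
$\|\Gamma-\pi\|\geq C^{-N}$.
\end{enumerate}
\end{cor}

\begin{proof}
A translation by $\lambda$ changes the Mahler measure of a linear factor by a factor of at
most 2. So we may assume $\lambda=0$ and $59\leq|y|\leq61$, with 9 in place of 8. Take $f$
as in (\ref{FAST}) with degree $N$, $\gamma=1/4$ and a large $\Lambda$. Let $\Pi$ be the
monic polynomial with simple zeros at the points $x_j$ given by Proposition \ref{RIGID} for
$k=K+2$. Let $\Gamma$ be the principal part of $f/\Pi$ at 0, plus $e^{-\Lambda'N}/(x-y)$.
Statement 1 follows from Cauchy's formula.

Given $\pi$ as in 2, put $\pi':=f-\Pi(\Gamma-\pi)$. The only pole of $f-\Pi\Gamma$ is the
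simple pole $y$. Hence $\pi'$ is a $k$-approximant of $f$ without poles in $|x|>100$. It
equals $f$ at the $x_j$, so case 3 does not occur. In case 2, (\ref{MAHLER}) applied to
$(x-y)(\Gamma-\pi)$ at $y$ would give $e^{-\Lambda'N}\leq C^Ne^{-\Lambda N}$, which is false
for large $\Lambda$. So case 1 holds, and this is statement 2.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Prolongation of continued fractions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $[f]_{\cD}$ for the sum of the principal parts of a rational function $f$ at its
poles in a set $\cD$. The subscript may also be a point, or a polynomial, which stands for
its set of zeros. Let $f,f_1,f_2$ vanish at infinity and have denominators $Q,Q_1,Q_2$, with
$Q_1,Q_2$ coprime, and let $u$ be finite and non-null at the zeros of $Q$. The definition of
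the dual gives $(1/Q)^\vee=1/Q$ and
\begin{equation}\label{RULES}
([uf]_Q)^\vee=[f^\vee/u]_Q, \qquad
(f_1+f_2)^\vee=[f_1^\vee/Q_2^2]_{Q_1}+[f_2^\vee/Q_1^2]_{Q_2}.
\end{equation}
We need two further lemmas. The first one describes how to join two continued fractions.

\begin{lem}\label{FOLD}
Let $A\neq0$ and $H$ be rational functions vanishing at infinity, $Q$ the denominator of
$A$, and $B$ a non-constant polynomial. The convergents of
$$
A+\frac1{Q^2(B-H-A^\vee)}
$$
are those of $A$, followed by the functions obtained on replacing $H$ by one of its
convergents $\pi$. If $\pi$ has denominator $X$, the corresponding denominator is a constant
multiple of $QX(B-\pi-A^\vee)$.
\end{lem}

\begin{proof}
Write $A=p/Q$ and $pp^\vee-p_1Q=1$. Then $p_1/p^\vee$ is the penultimate convergent of $A$,
and
$$
A+\frac1{Q^2(w-A^\vee)}=\frac{wp-p_1}{wQ-p^\vee}
$$
is the continued fraction of $A$ with one more partial denominator, a constant multiple of
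$w$. Take $w=B-H$ and expand $H$. For $w=B-\pi$ there is no cancellation, because this
M\"obius map has determinant $-1$.
\end{proof}

The second one will show that a large pole can be lost for at most one value of a parameter.

\begin{lem}\label{TWO}
Let $X$ be a polynomial. Let $u_1$ and $u_2=\vartheta u_1$ be quotients of polynomials of
degree at most $n$, with order at least $\ell$, where $2^\ell\geq32n^2$. Suppose that
$\vartheta$ is finite and $|\vartheta-1|\geq1/n$ on $|x|\geq2\rho$. If $X(1+u_1)$ and
$X(1+u_2)$ have no zeros or poles in $|x|>\rho$, then $|u_1|\leq1$ and $X\neq0$ on
$|x|\geq2\rho$.
\end{lem}

\begin{proof}
The function $E:=(1+u_2)/(1+u_1)$ has at most $4n$ zeros and poles, all in $|x|\leq\rho$. So
the coefficient of $x^{-\nu}$ in $\log E$ has modulus at most $4n\rho^\nu$, and it vanishes
for $\nu<\ell$. Thus $|E-1|\leq16n2^{-\ell}$ on $|x|\geq2\rho$. Since
$E-1=(\vartheta-1)u_1/(1+u_1)$, we get $|u_1/(1+u_1)|\leq1/2$ there. Hence $|u_1|\leq1$,
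and $X\neq0$ because $X(1+u_1)\neq0$.
\end{proof}

The functions to be prolonged have all their poles near the origin, except for one with a
very small residue.

\begin{defn}
A rational function $g$ vanishing at infinity is {\it $(r,\delta)$-admissible of height} $P$
if
$$
g=g^\circ+\frac c{x-x_*}, \qquad 20\leq|x_*|\leq80, \qquad |c|=e^{-P}, \qquad
d(g)\leq\delta P,
$$
and $|g^\circ|\leq e^P$ outside two open disks of radius $\delta$ with centres in
$|x|\leq r$.
\end{defn}

\begin{thm}\label{STEP}
There are positive numbers $r_0$, $\delta_0(r)$ and $P_0(r,\delta)$ with the following
property. Let $r\leq r_0$, $\delta\leq\delta_0(r)$, and let $g$ be $(r,\delta)$-admissible
of height $P\geq P_0(r,\delta)$. Then there is an $(r/2,\delta/2)$-admissible function
$\tilde g$ of height at least $2P$, with its distinguished pole in $50\leq|x|\leq70$, such
that:
\begin{enumerate}
\item The convergents of $\tilde g$ are those of $g$, followed by others which all have a
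pole in $|x|>1$.
\item $|\tilde g^\circ-g^\circ|\leq e^{-P/4}$ for $|x|\geq r^{1/4}$.
\end{enumerate}
\end{thm}

The continued fraction of $\tilde g$ will have two halves, $A$ and $H$. The first one starts
like $g$ and continues with a modified resonant chain, which absorbs the poles of $g$. The
second one is a modification of the reversed chain, followed by the function $\Gamma$ of
Corollary \ref{SEED}. The role of $\Gamma$ is to make the new height large compared with the
new degree.

\begin{proof}
Put
$$
M:=\Big\lceil\frac{2P}{\log(1/r)}\Big\rceil, \qquad N:=\lceil\delta P\rceil.
$$
Given $r$, the parameters are chosen in this order: $\gamma$ small, $\Lambda$ large,
$\delta$ small, $\Lambda'$ large, $P$ large. We write $O(M)$ for quantities bounded by $M$
times a constant which depends only on $r$. We write $o(M)$ for those which this choice
makes smaller in modulus than any prescribed multiple of $M$. For instance, $P=O(M)$, while
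$\gamma M\log(1/r)$ and $N\log(1/\delta)$ are $o(M)$.

Let $f=p/x^M$ be as in (\ref{FAST}). Its length $K$ depends only on $\gamma$ and $\Lambda$.
So Proposition \ref{RIGID} applies to $f$ and to $f^\vee$ with $k:=30N$. Let $\Pi$ be the
monic polynomial with simple zeros at all the resulting points $x_j$. Its degree is less
than $2K$.

\step{Step 1. Choice of the origin.} Let $\cD$ be the union of the two disks of $g$ and the
point $x_*$. There is a point $a$ with $|a|\leq r/4$ such that:
\begin{itemize}
\item $a$ is at distance at least $r/20$ from the two centres;
\item $p(x-a)$ has at most $N$ zeros in the two disks;
\item $|p(x-a)|\geq(r/C)^{\gamma M}$ on their boundaries and at $x_*$.
\end{itemize}
Indeed, the first condition excludes at most a proportion $2/25$ of the area of
$|a|\leq r/4$. The second excludes at most a proportion $32\delta^2M/(r^2N)$, which is
small. For the third, use (\ref{MINMOD}) with $\rho=100$ and exceptional disks of total
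radius $\Sigma=r/100$. Each circle, and the point $x_*$, excludes an area of at most
$4\pi\Sigma(\Sigma+\delta)$, which is a proportion less than $1/50$.

Translations preserve convergents, and from now on the origin is at $a$. We choose $\lambda$
with $|\lambda|=r/4$, at distance at least $r/20$ from the two centres, and we put
$y:=-60x_*/|x_*|$. Let $\Gamma$ be given by Corollary \ref{SEED}, and
$$
Z:=(x-\lambda)^N(x-y), \qquad S:=(x-\lambda)^{4N}.
$$

\step{Step 2. Absorption of the poles of $g$.} Define
$$
\phi_1:=e^{-P}200^MZ^2/\Pi, \qquad \phi_0:=-[g/(\phi_1f)]_{\cD}, \qquad
\phi:=\phi_1(1+\phi_0).
$$
Then $\phi f+g$ has no poles in $\cD$. On the boundary of the union of the two disks we have
$|x|\leq2r$, so there
$$
|g/(\phi_1f)|\leq e^{2P+o(M)}(r/100)^M\leq e^{o(M)}100^{-M}.
$$
The residue of $g/(\phi_1f)$ at $x_*$ is at most $e^{o(M)}(81/200)^M$. By Cauchy's formula,
$|\phi_0|\leq1/2$ at distance at least $r/100$ from $\cD$.

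Write $\phi=U/V$, where $V$ is $\Pi$ times the denominator of $\phi_0$. Then $\deg V\leq3N$
and $\deg U\leq5N$. The polynomial $U$ is divisible by $Z^2$, it has leading coefficient
$e^{-P}200^M$, and its zeros lie in $0<|x|\leq100$. The zeros of $V$ are at distance at
least $r/25$ from 0 and $\lambda$. Since $\phi f$ vanishes at infinity,
\begin{equation}\label{ABSORB}
[\phi f]_0=g+\phi f-[\phi f]_\Pi.
\end{equation}
At distance at least $r/100$ from the zeros of $V$ and from $\cD$, we have
\begin{equation}\label{PHIF}
|\phi f|\leq e^{-P+o(M)}(200/|x|)^M, \qquad |x|\leq3000.
\end{equation}
Integrating over $|x|=1000$ and $|x|=2500$, we deduce that
\begin{equation}\label{PIPART}
|[\phi f]_\Pi|\leq e^{-P+o(M)}5^{-M}, \qquad |x|\leq900 \mbox{ or } |x|\geq2600.
\end{equation}

\step{Step 3. The first half.} Let $\tau$ be one of the numbers $le^{-\Lambda M/2}$,
$l=1,\dots,3M$, and put
$$
t:=\frac\tau{x^{2M+4N}S^2V}, \qquad \Delta:=\phi f-[\phi f]_\Pi-[t]_V.
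$$
By Cauchy's formula, $|[t]_V|\leq\tau e^{O(M)}$ at distance at least $r/50$ from the zeros
of $V$. Hence $|\Delta|_{3000}\leq e^{-P+o(M)}5^{-M}$. Let $\Delta_N$ be the sum of the
terms of order at most $2N$ in the expansion of $\Delta$ at infinity in powers of
$1/(x-\lambda)$. Define
$$
\psi:=e^{-2P}/S-\Delta_N, \qquad A:=[\phi f]_0-[t]_V+\psi.
$$
The denominator of $A$ is $x^MVS$. By (\ref{ABSORB}), $A=g+\Delta+\psi$, so
$\ord(A-g)>2N$. Thus the convergents of $A$ with $d(\pi)\leq N$ are exactly those of $g$.
Cauchy's estimates give
\begin{equation}\label{SMALL}
|\Delta_N|+|\psi|\leq e^{-P+o(M)}5^{-M} \mbox{ for } |x-\lambda|\geq\delta/4, \qquad
|A-g|_{3000}\leq e^{-P+o(M)}5^{-M}.
\end{equation}

We claim that, except for at most $K$ values of $\tau$, every convergent $\pi$ of $A$ with
$d(\pi)>N$ has a pole in $|x|>2$. Suppose that $\pi$ has none, and let
$$
\pi':=f-\frac{A-\pi}\phi=\frac VU\big(\pi-(A-\phi f)\big).
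$$
The denominator of $A-\phi f$ divides $VS$. Hence $\pi'$ has no poles in $|x|>100$, and
$|d(\pi')-d(\pi)|\leq9N$. Also $\ord(f-\pi')>2d(\pi)-3N$. So $\pi'$ is a $k$-approximant of
$f$. Comparing the residues of $A$ and $\phi$, we see that at the zeros of $\Pi$
\begin{equation}\label{VALUE}
f-\pi'=-\frac\tau{x^{2M+4N}S^2U}.
\end{equation}

We go through the cases of Proposition \ref{RIGID}. The value (\ref{VALUE}) is proportional
to $\tau$, and $2^{-m}$ is much smaller than $1/M$. So, for each $j$, case 3 can occur for
at most one value of $\tau$, and we discard these values. In case 2, (\ref{MAHLER}) bounds
(\ref{VALUE}) by $e^{-\Lambda M+O(M)}$. This is impossible, as its modulus is at least
$e^{-\Lambda M/2+O(M)}$.

In case 1 we have $d(\pi)\leq39N$. Let $X$ and $Q$ be the denominators of $\pi$ and $g$.
Since $d(\pi)>d(g)$, the function $QX(A-\pi)$ vanishes at infinity. Hence the polynomial
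$QX(g-\pi)$ is the polynomial part of $QX(g-A)$. By (\ref{SMALL}) and Cauchy's formula on
$|x|=3000$, its value at $x_*$ is at most $e^{-P+o(M)}5^{-M}$. But this value is
$cQ'(x_*)X(x_*)$, whose modulus is at least $e^{-P}$. This contradiction proves the claim.

\step{Step 4. The second half.} Let $W:=UVS^2$. This polynomial has degree at most $16N$, it
is divisible by $\Pi Z^2$, and $\log\|W\|=O(M)$. By (\ref{RULES}),
\begin{equation}\label{ADUAL}
A^\vee=\Big[\frac{f^\vee}W\Big]_0-\Big[\frac{x^{4N}}{\tau V}\Big]_V
+\Big[\frac{\psi^\vee}{x^{2M}V^2}\Big]_\lambda,
\qquad \psi^\vee=\frac{e^{2P}}S+e^{4P}\Delta_N.
\end{equation}
The last formula holds because $S$ divides $(S\Delta_N)^2$. For $\epsilon>0$ define
$$
H:=-[f^\vee/W]_0+\epsilon[\Gamma/x^{2M}]_Z.
$$
This function does not depend on $\tau$. Its denominator is $x^MZ$, and by (\ref{RULES})
$$
H^\vee=-Wf/Z^2+\Gamma^\vee/\epsilon.
$$
We claim that, for some $\epsilon=e^{O(M)}$, every convergent $\pi$ of $H$ without poles in
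$|x|>4$ satisfies
\begin{equation}\label{POOR}
\|H-\pi\|\geq e^{\Lambda M+O(M)}.
\end{equation}

Since $f^\vee+WH$ is a polynomial, $\pi':=f^\vee+W(H-\pi)$ is a $k$-approximant of $f^\vee$
whose denominator divides that of $\pi$. It equals $f^\vee$ at the zeros of $\Pi$, so case 3
of Proposition \ref{RIGID} does not occur. Case 1 gives (\ref{POOR}). It remains to exclude
case 2, in which $d(\pi)\geq M$.

In that case let $X$ be the denominator of $\pi$ and $Y:=x^MZX(H-\pi)$. This polynomial is
not null, since $H$ has a pole at $y$, and $\deg Y<M+N+1-d(\pi)\leq N+1$. Define $X_1$ by
$$
\frac{X_1}Z:=\frac X{x^MZ}+\frac{YWf}{Z^2}.
$$
By (\ref{DUAL}), $X_1/Z-Y\Gamma^\vee/\epsilon$ is a polynomial, and hence so is $X_1$.
Evaluation at a zero of $\Pi$ shows that $X_1\not\equiv0$. Both terms on the right have
order greater than $\deg Y$, so $\deg X_1+\deg Y<\deg Z$. Let
$\pi_1:=\Gamma-Y/(\epsilon X_1Z)$. Then $X_1\pi_1$ is a polynomial, again by (\ref{DUAL}),
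and $\ord(\Gamma-\pi_1)>2\deg X_1$. So $\pi_1$ is a convergent of $\Gamma$, and
$$
X=x^MX_1(1+u), \qquad u:=-\epsilon Wf(\Gamma-\pi_1).
$$
The denominator $X_2$ of $\pi_1$ divides $X_1$, and $X_2(1+u)$ has no pole other than 0. It
follows that $X_2(1+u)$ has no zeros in $|x|>4$.

Let $\epsilon$ run over the numbers $le^{C_1M}$, $l=1,\dots,N+3$, and suppose that the same
$\pi_1$ arises for two of them. By Lemma \ref{TWO} with $n=10M$, the function $\pi_1$ has no
poles in $|x|\geq8$, and $|u|_8\leq1$. But then Corollary \ref{SEED} gives
$\|u\|\geq\epsilon e^{O(M)}$. This contradicts (\ref{MAHLER}) if $C_1=C_1(r)$ is large. As
$\Gamma$ has at most $N+2$ convergents, case 2 does not occur for some $\epsilon$. We fix
this $\epsilon$.

\step{Step 5. Joining the two halves.} Let $B$ be the polynomial part of $x^{4N}/(\tau V)$,
and let $\tilde g$ be the function of Lemma \ref{FOLD}. By (\ref{ADUAL}),
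$$
B-H-A^\vee=\frac{x^{4N}}{\tau V}(1-\zeta_0-\zeta_1), \qquad
\tilde g=A+\frac t{1-\zeta_0-\zeta_1},
$$
where
$$
\zeta_0:=\frac{\tau V}{x^{4N}}[A^\vee+H]_\lambda, \qquad
\zeta_1:=\frac{\tau V}{x^{4N}}[H]_y.
$$
Let $\Omega$ be the complement of the open disks of radius $\delta/2$ centred at 0 and
$\lambda$. Cauchy's formula on $|x-\lambda|=\delta/4$, with (\ref{SMALL}), (\ref{ADUAL}) and
Corollary \ref{SEED}, bounds $[A^\vee+H]_\lambda$ by $e^{O(M)}$ on $\Omega$. The residue of
$H$ at $y$ is at most $e^{O(M)-\Lambda'N}$. Since $\Lambda$ is large,
\begin{equation}\label{ZETA}
|\zeta_0|\leq e^{-M} \mbox{ on } \Omega, \qquad
|\zeta_1|\leq e^{-M-\Lambda'N} \mbox{ on } \Omega\cap\{|x-y|\geq1\}.
\end{equation}

Let $\pi$ be a convergent of $H$, with denominator $X$. By Lemma \ref{FOLD}, the denominator
of the corresponding convergent of $\tilde g$ is a constant multiple of
$$
x^{M+4N}S(1-\zeta_0)\,X(1+u_\tau), \qquad
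u_\tau:=\frac{\tau V(H-[H]_y-\pi)}{x^{4N}(1-\zeta_0)}.
$$
Suppose that it has no zeros in $|x|>2$ for two values of $\tau$. We have
$\ord u_\tau\geq N$, and $u_\tau$ depends on $\tau$ only through the factor
$\tau/(1-\zeta_0)$. By (\ref{ZETA}), Lemma \ref{TWO} applies with $n=10M$. So $\pi$ has no
poles in $|x|\geq4$, and $|u_\tau|_4\leq1$. This gives
$|H-\pi|_4\leq e^{\Lambda M/2+O(M)}$, contrary to (\ref{POOR}) and (\ref{MAHLER}).

Each of the at most $M+N+2$ convergents of $H$ therefore excludes at most one value of
$\tau$, and Step 3 excludes at most $K$ more. We fix one of the remaining values. All the
convergents of $\tilde g$ after $g$ then have a pole in $|x|>2$. Returning to the original
variable, we obtain statement 1.

\step{Step 6. The remaining estimates.} By Lemma \ref{FOLD}, the denominator of $\tilde g$
is $x^{2M+4N}SZ(1-\zeta_0-\zeta_1)$. Its degree is at most $3M$. By (\ref{ZETA}) and
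Rouch\'e's theorem it has just one zero in $\Omega$, which is simple and lies in $|x-y|<1$.
The function $A+t/(1-\zeta_0)$ is holomorphic in this disk, and on its boundary it differs
from $\tilde g$ by at most $e^{-\Lambda'N}$. So the residue of $\tilde g$ has modulus
$e^{-\tilde P}$ with $\tilde P\geq\Lambda'N$.

On the boundary of $\Omega$, both $|A|$ and $|t|$ are at most $e^{O(M)}\delta^{-2M}$. By the
maximum principle, $\tilde g^\circ$ satisfies such a bound on all of $\Omega$. Since
$\Lambda'$ is chosen after $\delta$, we can make $\tilde P$ exceed $2P$, $6M/\delta$ and the
logarithm of this bound. In the original variable the new centres are $a$ and $a+\lambda$.
Hence $\tilde g$ is $(r/2,\delta/2)$-admissible of height $\tilde P$.

Finally, consider
$$
\tilde g-g=\phi f-[\phi f]_\Pi-[t]_V+\psi+\frac t{1-\zeta_0-\zeta_1}
$$
on the circle $|x|=r^{1/4}/2$. By (\ref{PHIF}), the first term is at most
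$e^{-P+o(M)}(400r^{-1/4})^M\leq e^{-P/3}$, if $r_0$ is small. By (\ref{PIPART}),
(\ref{SMALL}) and the size of $\tau$, each of the other terms is at most $e^{-P}$. The same
is true of $g-g^\circ$ and $\tilde g-\tilde g^\circ$. So
$|\tilde g^\circ-g^\circ|\leq e^{-P/4}$ on this circle, and by the maximum principle outside
it. This proves statement 2.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications to the Pad\'e approximants}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

It only remains to iterate Theorem \ref{STEP}, with an occasional change of scale.

\begin{thm}\label{THM}
There is an entire function $\Phi$ such that, for all large $n$, the Pad\'e approximant
$[n/n]$ has a pole $z_n$, and
$$
\lim_{n\to\infty}z_n=0.
$$
The functions with this property are dense in the space of entire functions with the
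topology of locally uniform convergence.
\end{thm}

\begin{proof}
Adding a constant to $\Phi$ does not change the poles of $[n/n]$. So it is enough to
approximate a polynomial $\varphi$ with $\varphi(0)=0$. Fix $r_1\leq r_0$ and
$\delta_1\leq\delta_0(r_1)$. For large $P_1$, the function
$$
g_1(x):=\varphi(1/x)+\frac{e^{-P_1}}{x-50}
$$
is $(r_1,\delta_1)$-admissible of height $P_1\geq P_0(r_1,\delta_1)$. Put $a_1:=1$.

Suppose that $g_s(a_sx)$ is $(r_s,\delta_s)$-admissible of height $P_s$, with
$\delta_s\leq\delta_0(r_s)$ and $P_s\geq P_0(r_s,\delta_s)$. We define $g_{s+1}(a_sx)$ as
the prolongation given by Theorem \ref{STEP}. It is admissible whether we keep or halve each
of $r_s$ and $\delta_s$. We may also keep or double $a_s$. Indeed, replacing $\tilde g(x)$
by $\tilde g(2x)$ preserves admissibility and increases the height by $\log2$.

The height at least doubles at each step. So, after keeping the parameters for a while, we
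can halve $\delta_s$ without losing the hypotheses of Theorem \ref{STEP}. After doing this
often enough, we can halve $r_s$ in the same way. Thus we can make $r_s\to0$. We double
$a_s$ once after every eight halvings of $r_s$. Then
$$
a_s\to\infty, \qquad a_s\leq2^s, \qquad a_sr_s^{1/4}\leq r_1^{1/4}, \qquad
a_sr_s^{1/4}\to0, \qquad P_s\geq2^{s-1}P_1.
$$

Let $g_s^\circ$ be $g_s$ minus its principal part at the distinguished pole. We have
$|g_{s+1}^\circ-g_s^\circ|\leq e^{-P_s/4}$ for $|x|\geq a_sr_s^{1/4}$. Hence $g_s^\circ$
converges, uniformly on compact subsets of $\overline\C\setminus\{0\}$, to a holomorphic
function $g$. The function $\Phi(z):=g(1/z)$ is entire, and
$$
|\Phi(z)-\varphi(z)|\leq\sum_{s\geq1}e^{-P_s/4}, \qquad |z|\leq r_1^{-1/4}.
$$
As $r_1$ is arbitrarily small and $P_1$ is arbitrarily large, this gives the required
approximation.

The coefficient of $x^{-n}$ in $g_s-g_s^\circ$ has modulus at most $e^{-P_s}(80a_s)^n$,
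which tends to 0 as $s\to\infty$. So the coefficients of $g_s$ at infinity tend to those of
$g$. Each $g_s$ is a convergent of all the later ones, and therefore it is a convergent of
$g$. The degrees $d(g_s)$ are strictly increasing. The convergents $\pi$ of $g$ with
$d(g_s)<d(\pi)\leq d(g_{s+1})$ are the ones added at step $s$, so each of them has a pole in
$|x|>a_s$. Consequently $[n/n]$ has a pole in $|z|<1/a_s$ for every $n\geq d(g_{s+1})$.
\end{proof}

\begin{cor}
There is an entire function for which no subsequence of the diagonal Pad\'e approximants
converges to it uniformly on any neighbourhood of the origin, even in the spherical metric.
In particular, the Baker--Gammel--Wills conjecture fails for entire functions and for
functions meromorphic in the plane, and it cannot be restored by shrinking the disk.
\end{cor}

\begin{rem}
By \cite{Nu70,Po73}, the approximants of $\Phi$ still converge to $\Phi$ in capacity on
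compact sets. By \cite{Bo83,Lu19}, the counterexamples form a set of the first category. The
proof selects the chains through extremal problems, so it gives no closed formula for
$\Phi$, and we have not estimated its growth.
\end{rem}

\end{document}
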